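\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\tilde O}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\Load}{\mathsf{Load}}
\newcommand{\Attach}{\mathsf{Attach}}
\newcommand{\Route}{\mathsf{Route}}

\title{Strongly Polynomial Maximum Flow in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas strongly polynomial algorithm that finds a maximum flow in any directed network with $n$ nodes, $m$ arcs and real capacities in $m\log^{O(1)}m$ expected time. The best previous bound for general networks was $O(mn)$. Dadush, Orlin, Sidford, and V\'egh (SODA 2026) obtained $\Ot(n^{\omega-1}m_c)$, where $m_c$ counts nodes and capacitated arcs, and $m^{1+o(1)}W$ for networks of treewidth $W$. Our bound needs no structural assumption and is optimal up to logarithmic factors.

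The algorithm maintains no reachability information. It scales up the demands, keeps a flow that only increases, and stores the conservation error in a hierarchy of auxiliary undirected graphs. This reveals the orders of magnitude in an optimal flow. The exact values then follow from the nearly linear weakly polynomial algorithm of Wice.
\end{abstract}

\section{Introduction}

In the maximum flow problem we are given a directed graph with $n$ nodes and $m\ge n-1$ arcs, a source $s$, a sink $t$, and capacities $u_e\in[0,\infty]$. We seek a feasible $s$--$t$ flow of largest value, which we assume is finite. An algorithm is \emph{strongly polynomial} if its number of arithmetic operations and comparisons is polynomial in $m$ alone and, on rational input, all its numbers have polynomial encoding length. Each such operation takes unit time.

For integer capacities bounded by $U$, Chen, Kyng, Liu, Peng, Probst Gutenberg, and Sachdeva~\cite{CKL22} achieved $m^{1+o(1)}\log U$ time, and Wice~\cite{Wice} recently achieved $m\log^{O(1)}(mU)$ expected time. For strongly polynomial algorithms the general bound has remained $O(mn)$, by King, Rao, and Tarjan~\cite{KRT} and Orlin~\cite{Orlin13}.

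\paragraph{Structured networks.}
Dadush, Orlin, Sidford, and V\'egh~\cite{DOSV} improved on $O(mn)$ in two settings. If there are $m_c$ nodes and capacitated arcs in total, they obtain $\Ot(n^{\omega-1}m_c)$ randomized time, and almost the same bound deterministically. Given a tree certifying tree-depth $W$, they obtain $m^{1+o(1)}W$. Karczmarz and Pilarski~\cite{KP} parallelized their framework with $\Ot(mn)$ work.

This framework and Orlin's may pass through $\Omega(m)$ capacity scales. Few arcs belong to a typical scale, but the flow at that scale can use all the larger arcs. In~\cite{DOSV} the larger arcs are summarized by an \emph{incremental transitive cover}. The best bound given there for this data structure in general graphs is $O(mn)$, and it is shown to need $m^{3/2-o(1)}$ time under the OMv conjecture.

\subsection{Our results}

We remove the structural assumptions and the need for transitive covers.

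\begin{theorem}\label{thm:main}
There is a Las Vegas strongly polynomial algorithm that computes a maximum flow and a minimum cut in any directed network with $m$ arcs and real capacities in $m\log^{O(1)}m$ expected time.
\end{theorem}

The standard linear-size reductions give the following. The bound in~\cite{DOSV} for these three problems is $\Ot(n^\omega)$.

\begin{corollary}
Maximum node-capacitated flow, maximum bipartite $b$-matching, and maximum weight closure can be solved in strongly polynomial $m\log^{O(1)}m$ expected time.
\end{corollary}

The exponent of the logarithm is large, and we have not tried to reduce it. We do not obtain a deterministic algorithm.

\subsection{Overview of the algorithm}

We first pass to an uncapacitated transshipment problem on an acyclic graph. We multiply its demands by a growing factor and maintain a flow $f$ that never decreases. An arc is contracted when its flow reaches a fixed polynomial. Each increase multiplies $1+f_e$ by $1+1/\mathrm{polylog}(m)$, so there are only $\Ot(m)$ increases. We must find the arcs to increase, and show that the wrong ones never reach the threshold.

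The difference between the demands and the net inflows of $f$ is carried by undirected \emph{links} that act as springs. An arc receives flow when the spring parallel to it is not stretched enough. We keep the displacements of the springs approximately consistent around all cycles. Short cycles are checked in small balls, and long cycles are delegated to a smaller graph, recursively. The analysis has three main ingredients.

\begin{enumerate}[(i)]
\item \emph{Only a few fixed cuts matter.} A link's capacity need not be realizable in the input graph. It is enough that each fixed cut is not inflated much in expectation. This permits a simple online sparsifier with polylogarithmic loss, even for adaptive input.
\item \emph{Overloading a spring releases much more energy than repairing it costs.} An energy argument therefore bounds all changes to the hierarchy. Each level loses a polylogarithmic factor in accuracy, but it shrinks by a larger polylogarithmic factor, which pays for the extra precision.
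\item \emph{Demands are cheap on average.} The demand of one scale may be expensive to route through the links, but contractions make it almost free $O(\log m)$ scales later. We show that any such sequence of demands has nearly linear total cost.
\end{enumerate}

\paragraph{Relation to earlier techniques.}
Scaling with contraction is due to Orlin~\cite{Orlin93}. Improving a flow along cycles of good ratio in a dynamic hierarchy follows~\cite{CKL22,CKL24}, and our elementary step is the cycle update of Kelner, Orecchia, Sidford, and Zhu~\cite{KOSZ}. Balls, pivots, and doubly exponential size reduction appear in~\cite{ASZ,FNP}, and our pivot rule is an online relative of star contraction~\cite{AEG}. Lengths that grow exponentially with load come from online routing~\cite{AAF}. Section~\ref{sec:route} adapts the oblivious routing of Rozho\v{n}, Grunau, Haeupler, Zuzic, and Li~\cite{RGH}. The counting argument in Lemma~\ref{lem:free} comes from work on parallel greedy and fault-tolerant spanners~\cite{HHT,BHP}.

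\subsection{Overview of the paper}
Section~\ref{sec:prelim} gives the reduction and our conventions. Sections~\ref{sec:sparse} and~\ref{sec:hier} develop the data structures. Section~\ref{sec:alg} states the scaling algorithm, and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:final} recovers an exact flow and proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. Every arc, and every link introduced later, has a fixed orientation. A \emph{flow} is a real vector $\chi$ on arcs or links, and its \emph{demand} $\partial\chi$ is its vector of net inflows. For $a=(u,v)$ put $\nabla_ay=y_v-y_u$, so that $\langle\partial\chi,y\rangle=\sum_a\chi_a\nabla_ay$.

\paragraph{Acyclic instances.}
An \emph{acyclic instance} is an acyclic digraph $(V,E)$ with two \emph{ground nodes} $o_0,o_1$. Every other node $v$ has a real demand $b_v$ and arcs $(o_0,v)$ and $(v,o_1)$. The task is to find $g\ge0$ that meets these demands and minimizes the flow into $o_1$.

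\begin{lemma}\label{lem:reduce}
Maximum flow reduces, in $O(m\log m)$ additions, subtractions and comparisons, to an acyclic instance of size $O(m)$.
\end{lemma}
\begin{proof}
Delete the arcs entering $s$ or leaving $t$, and replace infinite capacities by the sum of the finite ones. Let $c_v$ be the total capacity leaving $v$, and let $\nu$ be the maximum flow value. Replace each arc $e$ by a node of demand $-u_e$ with arcs to both ends of $e$. Put $b_s=0$, $b_t=\sum_eu_e$, and $b_v=c_v$ for the other original nodes, and add the ground nodes.

A maximum flow $x$ gives a solution of cost $c_s-\nu$, in which node $e$ sends $x_e$ to the head and $u_e-x_e$ to the tail. Conversely, in an optimal solution we can move the flow on ground arcs from the nodes $e$ to their ends at no extra cost. This yields $0\le x\le u$ with
\[
x(\text{arcs leaving }s)-\textstyle\sum_{v\ne s,t}(\partial x)_v^+\ \ge\ \nu .
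\]
Make $x$ acyclic in $O(m\log m)$ time~\cite{ST}. Remove excesses by reducing inflows in reverse topological order, and then remove deficits by reducing outflows in topological order. The result is a feasible flow of value at least $\nu$.
\end{proof}

\paragraph{Cuts.}
For the analysis, extend $b$ to $o_0,o_1$ by their net inflows in an optimal solution. The optimal flows are then the $g\ge0$ with $\partial g=b$. A \emph{cut} is a vector $y\in\{0,1\}^V$ with $\nabla y\ge0$, $y_{o_0}=0$ and $y_{o_1}=1$. Let $\gamma_e$ be the largest value of $g_e$ over optimal flows. Linear programming duality and total unimodularity give a cut $y^*$ with $\langle b,y^*\rangle=0$, and also
\[
\gamma_e=\min\{\langle b,y\rangle:\ y\text{ is a cut with }\nabla_ey=1\}.
\]
Fix a minimizer $y^e$ for each arc. Let $N\ge|V|+|E|$ be a power of two that exceeds a large absolute constant. By averaging, fix an optimal flow $\bar g$ with $\bar g_e\ge\gamma_e/N$ for all $e$.

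\paragraph{Conventions.}
Let $L$ be the least power of two with $L\ge\log^3N$. The notation $\Ot(\cdot)$ hides powers of $L$. All capacities, weights and lengths in our data structures lie in $[2^{-L/3},2^{L/3}]$, so they span fewer than $L$ powers of two. We justify this in Section~\ref{sec:alg}.

For a family $S$ of node pairs with weights or capacities $w$, put $\TV_y(S)=\sum_{uv\in S}w_{uv}|y_u-y_v|$. Our bounds on expectations hold at any bounded stopping time, and operations may depend on earlier random choices. Only the vector $y$ must be fixed in advance.

The following result is used only in Section~\ref{sec:final}.

\begin{theorem}[{\cite[Theorem 2.1]{Wice}}]\label{thm:wice}
On a directed multigraph with $k$ nodes and arcs, with integral capacities, costs and demands of magnitude at most $U$, a Las Vegas algorithm finds an integral minimum-cost flow, or certifies infeasibility, in $k\log^{O(1)}(k+U)$ expected time.
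\end{theorem}

\section{Pivots and Online Sparsification}\label{sec:sparse}

\subsection{The pivot structure}

This structure has a parameter $k$ and a growing set of nodes called \emph{hubs}. A \emph{witness} is a multiset of $k$ nodes in which only hubs may repeat. The operation $\Load(v,\delta,X)$ adds $\delta>0$ to the \emph{load} of $v$ and records the witness $X$. Each loaded node has a current \emph{pivot} $p(v)$ and a \emph{pivot link} $(v,p(v))$ whose capacity is at least its load.

On the first load of $v$, and whenever the load exceeds the capacity, we create a new pivot link as follows. Put $q=1/\lceil\sqrt k\rceil$.
\begin{enumerate}
\item The capacity $W$ is the least power of two that is at least twice the load.
\item Choose one of the calls $\Load(v,\delta,X)$ made since the previous pivot link of $v$ was created, with probability proportional to $\delta$. Choose $u\in X$ uniformly.
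\item If $u$ is a hub, the pivot is $u$. Otherwise it is $\mathrm{ticket}(u,W)$ if that is defined, and $v$ if not.
\item With probability $q$, set $\mathrm{ticket}(u',W)=v$ for all non-hubs $u'\in X$.
\end{enumerate}
The load has at least doubled since the previous link was created, so the calls in step~2 have total weight at least $W/8$.

\begin{lemma}\label{lem:pivot}
Let $P$ be the family of all pivot links created, and let $n'$ be the number of nodes that appear in calls as non-hubs. For every fixed $y$,
\[
\E\,\TV_y(P)\le16\,\E\sum_{\Load(v,\delta,X)}\frac{\delta}{k}\sum_{u\in X}|y_v-y_u| .
\]
The expected number of distinct pivots that are not hubs is at most $3L\,\E n'/\sqrt k$.
\end{lemma}
\begin{proof}
Let $Z=\frac1q\sum\frac Wk|y_u-y_{\mathrm{ticket}(u,W)}|$, summed over the defined tickets. Consider one creation and condition on $X$. Put $A=\frac Wk\sum_{u\in X}|y_v-y_u|$. Let $B$ be the sum of $\frac Wk|y_u-y_{\mathrm{ticket}(u,W)}|$ over the non-hubs of $X$ that have a ticket. The new link contributes at most $A+B$ in expectation, and $Z$ changes by at most $A-B$ in expectation. The sum is at most $2A$. Averaging over step~2 and using $Z\ge0$ gives the first claim.

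Each node creates fewer than $L$ links, so at most $qL\,\E n'$ non-hubs write tickets in expectation. Each appearance of a pair $(u,W)$ without a ticket gives it one with probability $q$. Hence there are at most $L\,\E n'/q$ such appearances in expectation. Each is selected in step~2 with probability $1/k$. Finally, $q+1/(qk)\le3/\sqrt k$.
\end{proof}

\subsection{The sparsifier}

The sparsifier receives \emph{items} $(u,v,\delta)$ of weight $\delta>0$ on a set of at most $N$ nodes. It outputs capacitated links on the same nodes. Each item is immediately assigned a permanent \emph{route}, which is a $u$--$v$ walk of output links.

\begin{lemma}\label{lem:sparse}
There is a sparsifier with the following properties, where $n'$ is the number of nodes appearing in items.
\begin{enumerate}[(i)]
\item Routes have $O(\log\log N)$ links. The total weight routed over a link is at most its capacity.
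\item $\E\,\TV_y(\text{links})\le L^{10}\,\E\,\TV_y(\text{items})$ for every fixed $y$.
\item The expected number of links is at most $2L^9\,\E n'$.
\item The expected running time is $\Ot(1)$ times the expected number of items.
\end{enumerate}
\end{lemma}
\begin{proof}
Stage $i$ has a pivot structure without hubs and with parameter $k_i$, where $k_0=L^8$ and $k_{i+1}=\lceil k_i^{5/4}\rceil$. Input items enter stage $0$.

An item with $u=v$ gets the empty route. Otherwise, add its weight to the total for the pair $\{u,v\}$ at this stage. If the total now exceeds the capacity of the pair's current \emph{bundle}, or there is none, open a new bundle. Its capacity $W$ is the total rounded up to a power of two. The item takes the route of the current bundle.

A new bundle is output as a link, and is its own route, if $u$ or $v$ has fewer than $k_i$ bundles of capacity $W$. Otherwise let $X_u$ consist of the other ends of the last $k_i$ bundles of capacity $W$ at $u$. These are distinct. Call $\Load(u,W,X_u)$, do the same for $v$, and output any new pivot links that are not loops. Pass the item $(p(u),p(v),W)$ to stage $i+1$. The route of the bundle is the route of this item extended by the two pivot links.

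A stage with $k_i\ge N$ passes nothing on, so there are at most $3.2\log\log N+1$ stages. Part (i) now follows from the construction.

Within a stage, $\TV_y(\text{bundles})\le4\,\TV_y(\text{items})$. A bundle contributes to at most $k_i$ witnesses at each end. By Lemma~\ref{lem:pivot}, the pivot links therefore contribute at most $32\,\TV_y(\text{bundles})$ in expectation. Thus the output links and the passed items each contribute at most $132\,\TV_y(\text{items})$ in expectation. Summing over the stages gives (ii).

If $n_i$ nodes appear at stage $i$, it outputs at most $Lk_in_i$ links. Lemma~\ref{lem:pivot} gives $k_{i+1}\E n_{i+1}\le6Lk_i^{-1/4}k_i\,\E n_i\le\frac12k_i\,\E n_i$, which proves (iii). For (iv), store each witness as a pointer into an array of bundles. Writing tickets then costs $\Ot(k_in_i)$ at stage $i$, and everything else costs $\Ot(1)$ per item.
\end{proof}

\section{The Link Hierarchy}\label{sec:hier}

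We use the parameters
\[
D=L^{100},\qquad \mu_j=L^{36j},\qquad \varepsilon_j=\frac{L^{-18j}}{DL^{10}},\qquad \kappa_j=\frac{2L^8}{\varepsilon_j^2}.
\]
Note that $\kappa_{j+1}/\mu_j=\Ot(1)$, uniformly in $j$.

\subsection{Levels and cells}

\paragraph{Links.}
A link $a$ has a \emph{grade} $j$, a fixed capacity $w_a$, and a length $\ell_a$. The length starts at $\mu_j/w_a$ and changes only by \emph{doubling}. Links are never deleted. The \emph{mass} of $a$ is $w_a\ell_a$. Let $M_j$ be the total mass of grade $j$, and put $M=\sum_jM_j$. In addition there is one \emph{rigid link} $\circ=(o_0,o_1)$, of length zero, which has no grade or mass.

To \emph{charge} $\delta$ to a path is to add $\delta$ to a counter on each of its links. The \emph{price} of the charge is $\delta$ times the current length of the path. A link whose counter reaches $L^6w_a$ is doubled, which we call \emph{wear}. Every doubling resets the counter. No single operation will charge a link more than $3w_a$. Hence
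\begin{equation}\label{eq:wear}
\text{total charge on }a\le2L^7w_a,\qquad \text{mass added by wear}\le L^{-6}\cdot\text{total price}.
\end{equation}

\paragraph{Levels.}
Level $j$ is a growing undirected multigraph $H_j$ with $N_j$ links of grade $j$. The nodes of $H_0$ are $V$. The nodes of $H_{j+1}$ are the ground nodes, which all levels share, and new copies of some nodes of $H_j$. Each non-ground node enters its level with an \emph{anchor}, a link of capacity $1$ to $o_0$. We write $\dist$ for the current distance within a level.

The hubs of $H_j$ are the ground nodes and the nodes of degree more than $D$. Each level has a pivot structure with $k=D$. Let $\rho(v)$ be the least average distance from $v$ to a witness. The function $\rho$ is $1$-Lipschitz. The nodes at distance less than $\rho(v)$ from $v$ number fewer than $D$ and include no hub. An optimal witness is found in $\Ot(1)$ time by running Dijkstra's algorithm until it reaches $D$ nodes or a hub, which then fills the remaining places.

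For non-ground $v$, the operation $\Attach(v,\delta)$ finds an optimal witness $X$, charges $\delta/D$ to a shortest path to each element of $X$, and calls $\Load(v,\delta,X)$. Its price is $\delta\rho(v)$. A resulting pivot link joins $v$ to the copy of its pivot in $H_{j+1}$, which we again denote $p(v)$. It has grade $j+1$, belongs to neither graph, and is called an \emph{uplink}. For a ground node, $p(v)=v$ and $\Attach$ does nothing.

Apart from anchors, the links of $H_{j+1}$ are the output of a sparsifier to which level $j$ submits items. An item between $o_0$ and $o_1$ bypasses the sparsifier and is routed on the rigid link. When an uplink of capacity $W$ is replaced, we submit an item of weight $W$ between the old and new pivots. Its route is called a \emph{handover}.

\paragraph{Cells.}
There are two kinds of cell, each with a center $v$.
\begin{itemize}
\item A non-hub $v$ has one \emph{ball cell}. To build it, set $r(v)=\rho(v)/3$ and $B(v)=\{u:\dist(v,u)\le r(v)\}$. The cell consists of all links of $H_j$ incident to $B(v)$. Whenever such a link is added or doubled, the cell is rebuilt, or discarded if $v$ has become a hub.
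\item A hub $v$ has $r(v)=0$ and one cell for each incident link. The cell consists of that link and is rebuilt when the link is doubled.
\end{itemize}
Thus $B(v)$ is always the current ball of radius $r(v)$. It has fewer than $D$ nodes and contains no hub.

For each node $u\ne v$ of a cell, the \emph{span} $\Lambda(v,u)$ is the maximum of $r(v)$ and the $v$--$u$ distance inside the cell. The cell keeps an \emph{alias} for $u$: a $v$--$u$ walk consisting of the uplink of $v$, the route of an item, and the uplink of $u$, where uplinks at ground nodes are omitted. The alias is \emph{valid} if its uplinks are current and its length is at most $L^{-5}\Lambda(v,u)$.

Suppose an alias of span $\Lambda$ is missing or invalid. If $\rho(v)>6r(v)$, rebuild the cell. Otherwise issue a \emph{request} of weight $\delta=\mu_j/(7\Lambda)$:
\begin{enumerate}
\item Charge $\delta$ to a shortest $v$--$u$ path in the cell.
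\item Call $\Attach(v,\delta)$ and $\Attach(u,\delta)$.
\item Submit $(p(v),p(u),\delta)$ and form the new alias from its route.
\end{enumerate}
Doublings take effect after the request. Since $\rho(v),\rho(u)\le7\Lambda$, its price is at most $3\mu_j$. We repeat until all aliases are valid. The weights of all aliases that ever use a given link sum to at most its capacity.

\begin{lemma}\label{lem:cells}
Level $j$ builds $\Ot(N_j)$ cells and issues at most $\Ot(N_j)+7L^5M_{j+1}/\mu_j$ requests. At any time, each node is in fewer than $DL$ balls.
\end{lemma}
\begin{proof}
Consider the balls that contain $u$ and have radius in $[r,2r)$. Let $v$ be the center of the one built last. The others have not changed since then, so at that moment all their centers were at distance less than $3r(v)=\rho(v)$ from $v$. Hence there are fewer than $D$ of them, which proves the last claim.

There are at most $LN_j$ additions and doublings, and each affects $\Ot(1)$ cells. Any other rebuild doubles $r(v)$, so fewer than $L$ of those occur in a row. This bounds the number of cells.

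A cell has $\Ot(1)$ nodes, and each alias is invalidated fewer than $2L$ times by new uplinks. Every further request replaces an alias whose weight times length exceeds $L^{-5}\mu_j/7$. These products sum to at most $M_{j+1}$.
\end{proof}

Define $\hat r(u)=\max_v\,(r(v)-\dist(v,u))^+$. This function is $1$-Lipschitz, is at least $r(u)$, and vanishes at hubs. When it is positive, the ball of radius $\hat r(u)$ around $u$ lies in some $B(v)$. Every witness then has an element outside this ball, so
\begin{equation}\label{eq:rhat}
\hat r(u)\le D\rho(u).
\end{equation}

\subsection{Forces and relaxation}

We maintain a flow $\Phi$ on all links, initially zero. For a link $a$ of grade $j$, let $\phi_a$ be the change in $\Phi_a$ since $a$ was last doubled or created. Its \emph{displacement} and the total \emph{energy} are
\[
z_a=\kappa_j\ell_a\phi_a/w_a,\qquad \mathcal E=\tfrac12\sum_{a\ne\circ}z_a\phi_a .
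\]
Put $z_\circ=1$ and $z(\chi)=\sum_az_a\chi_a$. We identify a walk with its unit flow.

When $|\phi_a|\ge\varepsilon_jw_a$, the link \emph{breaks}, meaning that it is doubled. A break adds $w_a\ell_a$ to the mass and removes at least $L^8w_a\ell_a$ energy. Wear cannot increase the energy. No single update will exceed $\varepsilon_jw_a$, so
\begin{equation}\label{eq:force}
|\phi_a|\le2\varepsilon_jw_a,\qquad|\Phi_a|\le2L\varepsilon_jw_a .
\end{equation}

Regard a cell of level $j$ with valid aliases as a graph in which each alias is an extra edge whose length is its span. Write $\Lambda(C)$ for length in this graph. To \emph{examine} the cell, use Bellman--Ford to look for a simple cycle with $z(C)>\Lambda(C)/16$. If there is one, \emph{relax} it: subtract from $\Phi$ a flow of value
\[
\delta=\frac{\mu_j}{L^2\kappa_{j+1}\Lambda(C)}
\]
around $C$, and examine the cell again.

The cycle contains at most two aliases, so it traverses each link at most $2L$ times. Its links have total length at most $\Lambda(C)$, and each has capacity at least $\mu_j/(7\Lambda(C))$. The second-order change in $\mathcal E$ is therefore at most $7\delta\Lambda(C)/L$. Hence
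\begin{equation}\label{eq:relax}
\text{a relaxation decreases }\mathcal E+\Phi_\circ\text{ by at least }\delta\Lambda(C)/32=1/\Ot(1).
\end{equation}

A cell is examined after its aliases change. It is also examined when, since its last examination, the displacement of one of its own links has changed by $\ell_a/16$, or that of a link on an alias of span $\Lambda$ has changed by $\Lambda/(16L)$. Each link stores these thresholds in two heaps.

The hierarchy is \emph{settled} if all aliases are valid and no doubling or examination is pending. Every closed walk in a cell then satisfies
\begin{equation}\label{eq:cell}
|z(C)|\le\Lambda(C)/8 .
\end{equation}

\subsection{Lifting flows}

Call a flow on the links \emph{proper} if it uses no replaced uplink. Its \emph{cost at level $j$} is
\[
c_j(\chi)=\sum_{a\in H_j}\ell_a|\chi_a|+\sum_{v\in H_j}\hat r(v)\,|\chi_{\text{uplink of }v}| ,
\]
and its \emph{cost} is $c(\chi)=\sum_jc_j(\chi)$.

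\begin{lemma}\label{lem:lift}
Let the hierarchy be settled and let $\chi$ be proper.
\begin{enumerate}[(i)]
\item If $\partial\chi$ is supported on $H_j$, then some proper flow with the same demand avoids the non-ground nodes below level $j$ and has cost at most $\sum_{i\ge j}c_i(\chi)+L^{-5}\sum_{i<j}c_i(\chi)$.
\item If $\partial\chi=0$, then $|z(\chi)|\le c(\chi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $i$ be the lowest level that $\chi$ uses, and suppose its non-ground nodes have zero demand. We eliminate level $i$ while adding at most $L^{-5}c_i(\chi)$ to the cost at level $i+1$ and changing $z(\chi)$ by at most $c_i(\chi)/4$. Both claims follow by iteration, since a circulation supported on the rigid link is zero.

Decompose the flow on $H_i$ conformally into paths and cycles. The paths ending at a non-ground node have total value at most the absolute flow on its uplink.

Split each path into segments. A segment that starts at a hub is one link. A segment that starts at a non-hub $v$ continues until it first leaves $B(v)$, or until the path ends. Each segment $S$, say from $v$ to $u$, lies in a cell with center $v$. We have $\Lambda(v,u)\le\ell(S)$, except for a last segment that ends inside $B(v)$, where $\Lambda(v,u)=r(v)\le\ell(S)+\hat r(u)$. Replace $S$ by the alias for $u$, or delete it if $u=v$. This adds at most $L^{-5}\Lambda(v,u)$ to the length at level $i+1$. By~\eqref{eq:cell}, it changes $z$ by at most $(\ell(S)+\Lambda(v,u))/8$.

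For a cycle, walk around it repeatedly and split in the same way. If a segment never ends, the cycle lies in one cell, and we delete it using~\eqref{eq:cell}. Otherwise a starting point repeats. Then a positive multiple of the cycle is a concatenation of complete segments, which we replace as before and rescale.

Summing gives the claimed bounds. Each non-ground node of $H_i$ now has zero demand and no flow on any link other than its uplink, so its uplink also carries zero.
\end{proof}

\subsection{Routing a demand}\label{sec:route}

Given a demand $d$ on $V$ with sum zero, $\Route(d)$ builds a proper flow $\psi$ with $\partial\psi=d$. To \emph{move} demand $x$ from $u$ to $u'$ is to add $x$ units of flow from $u'$ to $u$ to $\psi$. Starting from $d^{(0)}=d$, we move all non-ground demand of $d^{(j)}$ to level $j+1$, obtaining $d^{(j+1)}$. When only ground demand remains, we put it on the rigid link.

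Call the non-ground nodes in the support of $d^{(j)}$ \emph{terminals}. For integers $|i|\le L/2$, put $r_i(v)=\min\{2^i,\hat r(v)/4\}$ and define the distribution
\[
\pi_i^v(u)\ \propto\ \bigl((1-\dist(v,u)/r_i(v))^+\bigr)^{\log D}.
\]
For a hub, let it be the point mass at $v$. The first of these distributions is always the point mass at $v$. Denote the last by $\pi^v$.

A clock runs from $0$ to $1$, and demand moves at the following rates.
\begin{enumerate}[(a)]
\item For each $i<L/2$ and each pair $u,u'$, it moves from $u$ to $u'$ along a shortest path at rate $\sum_vd^{(j)}_v\pi_i^v(u)\pi_{i+1}^v(u')$, summed over terminals $v$.
\item From each $u$, it moves at rate $\sum_vd_v^{(j)}\pi^v(u)$ along a shortest path to one terminal $v$ with $\pi^v(u)>0$.
\item What reaches a terminal in (b) moves up its current uplink.
\end{enumerate}
The rates telescope, so each terminal $v$ loses demand at rate $d_v^{(j)}$ and all other nodes of $H_j$ are balanced.

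The absolute amounts moved in (a) and (b) are charged to their paths. The absolute amounts in (c) are paid from a \emph{credit} at the terminal, which persists between calls and is renewed when it runs out.
\begin{itemize}
\item At a non-hub $v$, first rebuild its cell if $\rho(v)>6r(v)$. Then call $\Attach(v,\delta)$ with $\delta=\mu_j/(6\hat r(v))$ and obtain credit $\delta$. The price is at most $\mu_j$. Credit is forfeited whenever a ball containing $v$ is built or discarded.
\item At a hub, take $\delta$ to be the capacity of its uplink. The price is zero, and this happens fewer than $L$ times per hub.
\end{itemize}

The clock advances only when the hierarchy is settled, and the rates always refer to its current state. The distributions of $v$, and the paths they induce, lie in the ball that attains $\hat r(v)$. So a change of one cell requires $\Ot(1)$ recomputation. If an uplink is replaced while $\psi$ is being built or used, its flow in $\psi$ is transferred to the new uplink and the handover. Thus $\psi$ stays proper.

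The \emph{cost rate} is the sum of the absolute rates, weighted by path length in (a) and (b) and by $\hat r(v)$ in (c). Let $R$ be its integral over all levels and all calls. A fully used credit at a non-hub contributes $\mu_j/6$ to $R$. Together with Lemma~\ref{lem:cells}, this gives
\begin{equation}\label{eq:price}
\text{total price of all charges}\le\Ot\Bigl(\sum_jN_j\mu_j\Bigr)+21L^5M+7R .
\end{equation}

\begin{lemma}\label{lem:rate}
For every flow $\chi$ on $H_j$, the cost rate at level $j$ is at most
\[
L^2\Bigl(\sum_a\ell_a|\chi_a|+\sum_v\hat r(v)\,|(d^{(j)}-\partial\chi)_v|\Bigr).
\]
\end{lemma}
\begin{proof}
Let $T(v)$ be the vector with one block of entries $\pi_i^v(u)\pi_{i+1}^v(u')\dist(u,u')$ for each $i$, and a last block of entries $\pi^v(u)\hat r(u)$. If $\pi^v(u)>0$, then $\dist(u,v)$ and $\hat r(v)$ are $O(\hat r(u))$. So the cost rate is $O(\|\sum_vd_v^{(j)}T(v)\|_1)$. Clearly $\|T(v)\|_1=O(L\hat r(v))$. By linearity it suffices to show that $\|T(v)-T(v')\|_1=O(L\log D)\,\Delta$, where $\Delta=\dist(v,v')$.

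Consider block $i$ and put $r=r_{i+1}(v)$; the last block is similar. If $\Delta\ge r/8$, the block has norm $O(\Delta)$ in both vectors. Otherwise all four radii involved are $\Theta(r)$. For either index, let $x_u$ and $x'_u$ be the quantities raised to the power $k=\log D$ for $v$ and $v'$. They differ by $O(\Delta/r)$ and are nonzero for at most $2D$ nodes. Put $S=\sum_u(x_u^k+x_u'^k)\ge1$. H\"older's inequality gives
\[
\sum_u|x_u^k-x_u'^k|\le O(k\Delta/r)\,(2D)^{1/k}S^{1-1/k}=O(k\Delta/r)\,S .
\]
The normalized distributions, and hence their products, therefore differ by $O(k\Delta/r)$ in $\ell_1$. All distances in the block are $O(r)$.
\end{proof}

\section{The Scaling Algorithm}\label{sec:alg}

We maintain a partition of $V$ into \emph{components}, initially singletons, each with a representative node. A component is \emph{floating} if it contains no ground node. An arc is \emph{live} if its ends are in different components. We also maintain a flow $f\ge0$ on $E$ and a vector $\beta$, both initially zero, with
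\begin{equation}\label{eq:inv}
\partial f-\partial\Phi=\beta .
\end{equation}

\paragraph{Pushes and merges.}
Each live arc $e$ has a current parallel link $a$ in $H_0$. Its capacity is the largest power of two not exceeding $1+f_e$, and a new link is added whenever that value changes. If $z_a<2\ell_a$, we \emph{push}: add $w_a/\kappa_0$ to both $f_e$ and $\Phi_a$.

When $f_e$ reaches $N^3$, we \emph{merge} the two components, add $e$ to a forest $F$, and add a parallel \emph{merge link} of capacity $N^{20}$ to $H_0$. From now on, being settled also requires that no push or merge is pending. We settle after initialization and after every later change.

\paragraph{Steps.}
Put $\lambda_0=0$. While some floating component has $b(C)\ne0$, perform step $p=1,2,\dots$ as follows.
\begin{enumerate}
\item Set $\lambda_p=\max\{2\lambda_{p-1},\,N^{-10}/\max_C|b(C)|\}$, where $C$ ranges over floating components.
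\item At the representative of each floating $C$, let $d_p$ be $\lambda_pb(C)$ rounded toward zero to a multiple of $N^{-10}$. Balance the sum at $o_0$.
\item Compute $\psi=\Route(d_p)$.
\item \emph{Inject} the demand: while a clock runs from $0$ to $1$, change $\Phi$ at rate $-\psi$ and $\beta$ at rate $d_p$. The clock advances only in settled states.
\item Abort if some floating component has $\lambda_p|b(C)|>N^5$.
\end{enumerate}
We also abort if $M$ or the elapsed time exceeds $N^2$, or if level $J=\log N$ receives a link.

At the start of step $p$, every floating component has $\lambda_p|b(C)|\le2N^5$, so $\|d_p\|_1\le4N^6$. Each of the at most $2N$ components that ever exist has nonzero rounded demand in $O(\log N)$ steps. Hence the number of steps and the total support of the $d_p$ are $O(N\log N)$. A heap finds the supports, and binary search performs the rounding.

\paragraph{Number sizes.}
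The capacities in $H_0$ lie in $[1,N^{20}]$. Since $1\le w_a\ell_a\le N^2$, the range of capacities, lengths and weights widens by a factor $N^{O(1)}$ per level. All of them are thus $2^{\pm O(\log^2N)}$, as assumed.

We round weights, relaxation steps and the distributions $\pi_i^v$ to multiples of $2^{-10L}$, keeping the distributions normalized without enlarging their supports. The clocks advance in ticks of the same size. All flow identities remain exact, and all numbers inside the hierarchy have $\Ot(1)$ bits. Rounding and the second-order effect of ticks perturb our estimates by at most $2^{-L}$ in total, which we suppress. Priority queues skip to the next tick at which a threshold is crossed.

If arc $e$ ceases to be live in step $p$, define its \emph{scale} as $\sigma_e=1/(N\lambda_p)$.

\begin{theorem}\label{thm:scales}
With probability at least $9/10$, the algorithm terminates in $\Ot(N)$ time without aborting, and the following hold.
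\begin{enumerate}[(i)]
\item $\bar g_e=0$ for every arc that is still live.
\item $\bar g_e\le N^8\sigma_e$ for every other arc.
\item $\bar g_e\ge\sigma_e$ for every $e\in F$.
\end{enumerate}
\end{theorem}

\section{Analyzing the Scaling Algorithm}\label{sec:analysis}

A merge along $e$ in step $p$ is \emph{sound} if $\lambda_p\gamma_e\ge1$. Initialization counts as step $0$. We stop the process at termination, at an abort, or just before the first unsound merge. Unless stated otherwise, $M$, $N_j$ and $R$ refer to this time, as do \emph{final} lengths. Sound merges have $\gamma_e>0$, so $y^*$ is constant on components throughout.

\subsection{Size and distortion of the hierarchy}

Extend each cut $y$ to all levels by giving a copy the value of its original. By~\eqref{eq:inv},
\[
\gap(y):=\Phi_\circ+\langle\beta,y\rangle=\sum_ef_e\nabla_ey-\sum_{a\ne\circ}\Phi_a\nabla_ay .
\]

\begin{lemma}\label{lem:size}
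We have $\E N_j\le L^{-38j}\cdot O(N\log N)$, and hence $\E\sum_jN_j\mu_j=\Ot(N)$. If a fixed cut $y$ is always constant on components at some stopping time, then at that time
\[
\E\,\gap(y)\ge\tfrac12\,\E\sum_ef_e\nabla_ey-N .
\]
\end{lemma}
\begin{proof}
Clearly $N_0=O(N\log N)$. Level $j$ has at most $N_j$ non-ground nodes, of which at most $2N_j/D$ are hubs. By Lemma~\ref{lem:pivot}, level $j+1$ has at most $L^{-48}\E N_j$ non-ground nodes in expectation. Lemma~\ref{lem:sparse}(iii) then gives $\E N_{j+1}\le L^{-38}\E N_j$, anchors included.

Let $T_j$ be $\TV_y$ of the links of grade $j$. By~\eqref{eq:wear}, the sum of $\delta|y_u-y_v|$ over all charges of $\delta$ to $u$--$v$ paths at level $j$ is at most $2L^7T_j$. By Lemma~\ref{lem:pivot}, the uplinks of level $j$ contribute at most $32L^7\E T_j$ in expectation. The items from requests contribute at most the sum of these two quantities. The items from handovers contribute at most twice the second. Lemma~\ref{lem:sparse}(ii) now gives
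\[
\E T_{j+1}\le(32L^7+98L^{17})\,\E T_j+N\le\tfrac12L^{18}\,\E T_j+N,
\]
where $N$ accounts for anchors. So $\sum_jL^{-18j}\E T_j\le2\E T_0+N$. No merge link crosses $y$, so $T_0\le2\sum_ef_e\nabla_ey+2N$. The claim follows from~\eqref{eq:force}.
\end{proof}

\subsection{Demands that become free}

In an undirected graph $G$ with lengths, let $\|d\|_G$ be the minimum of $\sum_a\ell_a|\chi_a|$ over flows with $\partial\chi=d$.

\begin{lemma}\label{lem:free}
Let $G_1\subseteq\dots\subseteq G_{P+1}$ be connected graphs with $N^{O(1)}$ edges, fixed positive capacities and lengths, and total volume $\sum_aw_a\ell_a=\Omega$. Suppose their nonzero distances lie in at most $L$ intervals $(2^{i-1},2^i]$. If each $d_p$ can be routed in $G_p$ within the capacities, then
\[
\sum_{p\le P}\|d_p\|_{G_p}\le O(\log N)\sum_{p\le P}\|d_p\|_{G_{p+1}}+O(L\log^2N)\,\Omega .
\]
\end{lemma}
\begin{proof}
Let $\xi$ be $\Omega$ divided by the number of edges. Place $\lceil w_a\ell_a/\xi\rceil$ tokens at each end of each edge $a$. The number $K$ of tokens satisfies $\xi K\le4\Omega$. Put $k=\lceil\log K\rceil+1$.

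Two tokens located in $G_p$ \emph{conflict at time $p$} if their distance in $G_p$ exceeds $4k$ times their distance in $G_{p+1}$. Take a maximal matching $\mathcal M_p$ of conflicting pairs. Call a node of $G_p$ \emph{good} if it has an unmatched token.

By duality, $\|d_p\|_{G_p}=\langle d_p,y\rangle$ for some $y$ that is $1$-Lipschitz in $G_p$. On the good nodes, $y$ is $4k$-Lipschitz in $G_{p+1}$. Extend it from there to a $4k$-Lipschitz function $y'$ on $G_{p+1}$. Then $y-y'$ vanishes on good nodes and is $(4k+1)$-Lipschitz in $G_p$. The edges that touch the other nodes have volume at most $2\xi|\mathcal M_p|$. Pairing $y-y'$ with a routing of $d_p$ within the capacities gives
\[
\|d_p\|_{G_p}\le4k\|d_p\|_{G_{p+1}}+(4k+1)\cdot2\xi|\mathcal M_p| .
\]

It remains to show that $\sum_p|\mathcal M_p|\le2kKL$. Fix $i$. Form a multigraph on the tokens from all pairs of each $\mathcal M_p$ whose distance in $G_{p+1}$ lies in $(2^{i-1},2^i]$. Call a walk \emph{increasing} if it has $k$ edges with strictly increasing times.

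Suppose two distinct increasing walks have the same start and end. Remove their common suffix. Their last edges now meet at a token, so they have different times. Let $p$ be the later time. The ends of that edge are joined by fewer than $2k$ earlier edges. Their distance in $G_p$ is thus at most $2k\,2^i$, which contradicts their conflict. So there are at most $K^2$ increasing walks.

On the other hand, any $kK/2$ edges contain an increasing walk. To see this, put a walker on each token and, in time order, swap the two walkers at the ends of each edge. Some walker makes $k$ moves. By deleting edges one at a time, any $x$ edges contain at least $x-kK/2$ increasing walks. If the multigraph had $2kK$ edges, keeping each with probability $1/2$ would leave at least $kK/2$ increasing walks in expectation. There would then be at least $2^kkK/2>K^2$ in total, a contradiction.
\end{proof}

\subsection{Bounding the routing cost}

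Let $P_p$ be the following sum over the absolute amounts moved by $\Route(d_p)$. An amount in (a) or (b) is weighted by the final length of its path. An amount in (c) is weighted by the largest value of $\hat r(v)$ from then on. Let $Q_p$ be the final length of the flow that step $p$ transfers to handovers. Throughout step $p$ we have $c(\psi)\le P_p+Q_p$.

\begin{lemma}\label{lem:routecost}
We have $R\le L^5M$, $\ \sum_pP_p\le2L^7M+R$, and $\sum_pQ_p\le M$.
\end{lemma}
\begin{proof}
The total amount moved up from a node is at most its load. So the flow transferred to a handover is at most the weight of its item, and $\sum_pQ_p\le M$.

Consider an amount moved up from $v$. Let $\bar\rho$ be the average final length of the witness paths in the call to $\Attach$ that supplied its credit. At all later times $\rho(v)\le\bar\rho$. A ball built later, with center $u$, has $r(u)-\dist(u,v)\le\rho(v)\le\bar\rho$ when it is built, and its contribution to $\hat r(v)$ does not change while it exists. Hence $\hat r(v)$ never exceeds the maximum of $\bar\rho$ and its value when the amount was moved. By~\eqref{eq:wear}, all charges together have final length at most $2L^7M$. This proves the bound on $\sum_pP_p$.

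\emph{An auxiliary graph.}
Let $\hat G$ consist of all links, with $o_0$ and $o_1$ identified. A link of grade $0$ keeps its capacity, and any other link gets capacity $w_a/(DL^8)$. By~\eqref{eq:force}, $\Phi$ always respects these capacities. Each link gets its final length. To the length of an uplink $a$ of $v$ we add two terms: the largest value $\bar r_a$ of $\hat r(v)$ after $a$ is created, and the total final length $\bar h_a$ of the handovers of $v$ from the replacement of $a$ onward.

The loads that caused $a$ to be created have weight at least $w_a/8$. By~\eqref{eq:rhat}, the witness paths of each have average final length at least $\bar r_a/D$. So $\sum_aw_a\bar r_a\le16DL^7M$. The capacities of the uplinks of a node grow geometrically, so $\sum_aw_a\bar h_a\le2M$. Thus $\hat G$ has volume at most $2M$. Let $G_p$ be the part of $\hat G$ that exists at the start of step $p$.

\emph{Each $d_p$ can be routed in $G_p$ with congestion $O(1)$.}
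If $\lambda_p>2\lambda_{p-1}$, the anchors suffice. Otherwise, \eqref{eq:inv} shows that $d_{p-1}$ is routed with congestion $O(1)$ by the changes in $f$ and $\Phi$ during step $p-1$. The vector $d_p-2d_{p-1}$ has $\ell_1$-norm $O(N^6)$ and sums to $O(N^{-9})$ on each floating component. Merge links and anchors route it.

\emph{Each $d_p$ soon becomes almost free.}
Put $h=15\log N+1$. At the start of step $p+h$, each floating component has $\lambda_p|b(C)|\le N^{-10}$, and so $|d_p(C)|\le2N^{-9}$. Merge links and anchors give $\|d_p\|_{G_{p+h}}\le N^{-8}M$. Apply Lemma~\ref{lem:free} to each residue class of steps modulo $h$. The last demand of each class costs $O(M)$, because it has constant congestion. We obtain
\[
\sum_p\|d_p\|_{G_p}=O(L^2M).
\]

\emph{The cost rate.}
Consider a moment when the clock of $\Route(d_p)$ advances at level $j$. Take an optimal flow for $d_p$ in $G_p$. Balance the ground nodes on the rigid link, and make the flow proper using handovers. Its cost is at most $\|d_p\|_{G_p}$. Subtract the part of $\psi$ built for the levels below $j$, including its handovers. The difference has demand $d^{(j)}$. By Lemmas~\ref{lem:lift}(i) and~\ref{lem:rate}, the cost rate is at most $L^2(\|d_p\|_{G_p}+L^{-5}P_p+Q_p)$. Summing over the steps and the $J\le L^{1/3}$ levels gives
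\[
R\le L^{7/3}\bigl(O(L^2M)+L^{-5}R\bigr),
\]
and hence $R\le L^5M$.
\end{proof}

\subsection{The energy argument}

Let $M_{\rm br}$ be the mass added by breaks. The initial masses of all links sum to $\Ot(\sum_jN_j\mu_j)$. By~\eqref{eq:wear}, \eqref{eq:price} and Lemma~\ref{lem:routecost}, wear adds at most $\Ot(\sum_jN_j\mu_j)+28M/L$. Therefore
\begin{equation}\label{eq:mass}
M\le\Ot\Bigl(\sum_jN_j\mu_j\Bigr)+2M_{\rm br}.
\end{equation}

Our potential is $\Psi=\mathcal E+\gap(y^*)$, which starts at zero. Let $Y$ be its total decrease in relaxations. Let $X$ be the sum, over completed steps $p$, of $\frac{\lambda_p}{2N^3}\sum_e\bar g_e$, where $e$ ranges over the arcs that are live at the end of the step.

\begin{lemma}\label{lem:energy}
At all times, $\Psi+Y+X+L^8M_{\rm br}\le3L^7M$. Moreover, $\E[M+Y+X]=\Ot(N)$.
\end{lemma}
\begin{proof}
A push of $\delta$ raises $z_a$ by $\ell_a$ from a value below $2\ell_a$, so it raises $\Psi$ by at most $3\delta\ell_a$. The pushes on $a$ total at most $w_a$, so all pushes together add at most $3M$. Breaks remove at least $L^8M_{\rm br}$.

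During injection, $\Psi$ changes at rate $-z(\psi)+\langle d_p,y^*\rangle$. Let $S=\lambda_p\sum_{e\text{ live}}\bar g_e$. We compare $\psi$ with another flow $g$ of demand $d_p$. Put $\lambda_p\bar g_e$ on the current link of each live arc $e$. This gives each floating component net inflow $\lambda_pb(C)$. Correct the rounding errors with at most $N^{-9}$ flow in total on anchors. Then balance the nodes using merge links, each carrying $O(N^6+S)$, and the rigid link.

The links of live arcs have $z_a\ge2\ell_a$ and $\ell_a\ge N^{-3}$. By~\eqref{eq:force}, every link of $H_0$ has $|z_a|\le N\ell_a$. The anchors have total length at most $N^2$, and the merge links have total length at most $N^{-18}$. Hence
\[
z(g)-c(g)\ge g_\circ+S/(2N^3)-O(N^{-6}).
\]
Neither $\bar g$ nor a merge link crosses $y^*$, so $\langle d_p,y^*\rangle\le g_\circ+N^{-9}$. Lemma~\ref{lem:lift}(ii), applied to $\psi-g$, gives $z(\psi)\ge z(g)-c(g)-c(\psi)$. So $\Psi$ changes at rate at most
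\[
P_p+Q_p-S/(2N^3)+N^{-5}.
\]
The first claim now follows from Lemma~\ref{lem:routecost}.

By Lemma~\ref{lem:size}, $\E\Psi\ge-N$. So $\E[Y+X+L^8M_{\rm br}]\le3L^7\E M+N$. Substituting in~\eqref{eq:mass} gives $\E M\le\Ot(N)+6\,\E M/L$. The abort rules make $\E M$ finite, so $\E M=\Ot(N)$, and the bounds on $Y$ and $X$ follow.
\end{proof}

\subsection{Running time and correctness}

\begin{lemma}\label{lem:time}
The stopped process takes $\Ot(N)$ expected time.
\end{lemma}
\begin{proof}
Building a cell, issuing a request, renewing a credit, pushing, and examining a cell each take $\Ot(1)$ time, apart from the sparsifier work bounded in Lemma~\ref{lem:sparse}(iv). There are $\Ot(\sum_jN_j+M+R)$ cells, requests, renewals and doublings. There are at most $\kappa_0$ pushes per link, and by~\eqref{eq:relax} there are $\Ot(Y)$ relaxations.

Routing at one level takes $\Ot(1)$ time per terminal, renewal and cell change. The number of terminals grows from one level to the next only when an uplink is replaced. So over all steps and levels there are $\Ot(N+\sum_jN_j)$ terminals. The same bounds cover the supports of the flows $\psi$.

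It remains to count examinations triggered by displacements. Let $\mathcal W$ be the sum of $\ell_a|\Delta\Phi_a|$ over all updates. Pushes contribute at most $M$, and relaxations at most $32Y$. Injections contribute at most $\sum_p(P_p+Q_p)$ within the levels. They contribute at most $M$ on uplinks, because the total flow injected over an uplink is at most its capacity. So $\E\mathcal W=\Ot(N)$.

Let $V_a$ be the total variation of $z_a$ over time. A doubling resets $z_a$ to zero, and that jump is at most the variation since the previous reset. Hence $\sum_aw_aV_a\le2\kappa_{j+1}\mathcal W$, summed over the links of grades $j$ and $j+1$.

An alias of level $j$ with weight $\delta$ has span $\mu_j/(7\delta)$, so a link $a$ on it triggers $O(L\delta V_a/\mu_j)$ examinations. These weights sum to at most $w_a$. A link of $H_j$ lies in $\Ot(1)$ cells at a time, so it triggers $\Ot(V_a/\ell_a)=\Ot(w_aV_a/\mu_j)$ examinations of those cells. The total at level $j$ is $\Ot(\kappa_{j+1}\mathcal W/\mu_j)=\Ot(\mathcal W)$.
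\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scales}]
An abort in item~5 of a step implies $X\ge N^2/2$, since $|b(C)|$ is at most the total of $\bar g$ on live arcs. By Lemmas~\ref{lem:size}, \ref{lem:energy} and~\ref{lem:time} and Markov's inequality, every kind of abort has probability $\Ot(1/N)$.

Next fix an arc $e$, and also stop before the first step with $\lambda_p\gamma_e\ge1$. Every arc $e'$ merged until then has $\gamma_{e'}>\gamma_e$, so it does not cross $y^e$. Thus $y^e$ is constant on components, and it agrees with $y^*$ on those that are not floating. Since the $\lambda_p$ grow geometrically, $\langle\beta,y^e-y^*\rangle\le\sum_p(\lambda_p\gamma_e+N^{-9})\le3$. Therefore
\[
\gap(y^e)\le\Psi+3\le3L^7M+3 .
\]
Lemma~\ref{lem:size} now gives $\E f_e=\Ot(N)$ at this time. So $e$ causes the first unsound merge with probability $\Ot(N^{-2})$. By a union bound and Markov's inequality, with probability at least $9/10$ the algorithm terminates in $\Ot(N)$ time with only sound merges.

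In that event, (iii) follows from $\bar g_e\ge\gamma_e/N$. For (i) and (ii), consider any settled state. The live arcs form an acyclic graph on the components. Indeed, a directed cycle completed by merge links would be a circulation with $z>c$, by the estimates in Lemma~\ref{lem:energy}, contrary to Lemma~\ref{lem:lift}(ii).

So $\bar g$ decomposes into paths between components. No such path joins the components of $o_0$ and $o_1$, because $\bar g$ does not cross $y^*$. Hence every live arc has $\bar g_e\le\sum_{C\text{ floating}}|b(C)|$. This sum is zero at termination, and at most $2N^6/\lambda_p$ at the start of step $p$.
\end{proof}

\section{The Maximum Flow Algorithm}\label{sec:final}

\begin{lemma}\label{lem:recover}
Given the output of a run satisfying Theorem~\ref{thm:scales}, an optimal flow of the acyclic instance can be found in $\Ot(N)$ expected time.
\end{lemma}
\begin{proof}
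Delete the live arcs. By Theorem~\ref{thm:scales}(i), $b$ sums to zero on each component, which determines $b_{o_0}$ and $b_{o_1}$. The forest $F$ spans the components, and the ends of any remaining arc $e$ are joined in $F$ by arcs of scale at least $\sigma_e$.

Put $\underline x_e=\sigma_e$ on $F$ and $\underline x_e=0$ elsewhere, so that $\underline x\le\bar g$. Start from $x=\underline x$ and $\Delta=\infty$. Call $e$ \emph{dormant} if $N^8\sigma_e\le\Delta$, \emph{locked} if $\sigma_e\ge N^4\Delta$, and \emph{active} otherwise. Locked arcs are contracted. Let $q$ be the residual demand $b-\partial x$ on the contracted nodes. We maintain that $x\ge\underline x$, that $x=\underline x$ on dormant arcs, and that $\|q\|_1\le4N\Delta$.

While an unlocked arc remains, perform the following round. If no arc is active, lower $\Delta$ to the largest $N^8\sigma_e$ among the dormant arcs. The invariant holds because $q=\partial(\bar g-\underline x)$ on the contracted graph. Then, in either case, halve $\Delta$ and contract the newly locked arcs. Find an integral flow $h$ on the active arcs that minimizes $\|\lfloor q/\Delta\rfloor-\partial h\|_1$ on their ends, subject to $|h_e|\le8N$ and $x+\Delta h\ge\underline x$. Add $\Delta h$ to $x$.

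To check the invariant, discard the cycles from a conformal decomposition of $(\bar g-x)/\Delta$ in the contracted graph. What remains routes $q/\Delta$. It has absolute value at most $8N$ on every arc and at most $1$ on dormant arcs. Round it toward zero on active arcs and drop it on dormant arcs. This gives a feasible $h$ that leaves residual at most $2N\Delta$. The floors in the objective cost at most another $2N\Delta$.

With one extra node to absorb residuals, each round is a minimum-cost flow problem with polynomially bounded integral data. Its size is proportional to the number of active arcs, and each arc is active in $O(\log N)$ rounds. By Theorem~\ref{thm:wice}, all rounds take $\Ot(N)$ expected time.

Finally, route the remaining demand exactly on $F$. Suppose $e\in F$ became locked at the value $\Delta$. Just before that, each side of $e$ in its tree was a union of contracted nodes, so its residual was at most $8N\Delta$ in absolute value. That round and the later ones change this residual by at most $16N^2\Delta$. The correction on $e$ is thus smaller than $N^4\Delta\le\sigma_e\le x_e$. The resulting flow is nonnegative and has demand $b$, so it is optimal.
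\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:reduce} to obtain an acyclic instance with $N=O(m)$. Run the scaling algorithm and then Lemma~\ref{lem:recover}, and convert the result to an $s$--$t$ flow. In $O(m)$ operations, check that it is feasible and has no augmenting path; this also gives a minimum cut. Restart if the run aborts, fails the check, or exceeds a suitable $\Ot(m)$ time limit. Each attempt succeeds with probability at least $1/2$, and the output is always correct.

The numbers inside the hierarchy and the integral subproblems have $\Ot(1)$ bits. Each $1/\lambda_p$, $\sigma_e$ and $\Delta$ equals some $|b(C)|$ times a power of two with exponent $\Ot(m)$ in absolute value. The flow values are sums of polynomially many bounded integer multiples of these numbers and of the input capacities. All roundings have polynomial range and are done by binary search. Hence the algorithm is strongly polynomial.
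\end{proof}

\end{document}
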